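\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Characters of large depth and orbifold pencils]
{Characters of large depth and orbifold pencils: a theorem of de Franchis type for cyclic triple planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An irregular double plane is always composed with a pencil. We show that the same is true for every cyclic triple plane whose irregularity exceeds an absolute constant, whatever the degree and the singularities of the branch curve. Consequently the depth of a ramified character of order three, once it is large, is accounted for by a single orbifold pencil. The result extends to covers of ruled surfaces, and to covers of any degree other than $4$, $6$, $10$ with reduced branch curve. It yields uniform bounds for the Mordell--Weil ranks of the elliptic curves $v^2=u^3+f^2$.
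\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be the complement of a curve in $\PP^2$ and let $\chi\neq1$ be a torsion character of $\pi_1(U)$. Its \emph{depth} is $d(\chi)=\dim H^1(U,\chi)$. Artal Bartolo, Cogolludo-Agust\'{\i}n and Libgober \cite{acl} proved that orbifold pencils marked by $\chi$ give lower bounds for $d(\chi)$. Here we address the opposite question: does large depth force the existence of an orbifold pencil?

For order two the answer goes back to de Franchis \cite{df}: the Albanese image of an irregular double plane is a curve. The rigidity of hyperelliptic curves in abelian varieties \cite{pirola} is the counterpart for ruled surfaces. The statement fails for order three. Cyclic triple planes with two-dimensional Albanese image were studied by Comessatti \cite{com} and by Catanese and Ciliberto \cite{cc}, who showed that the Albanese variety is then a power of the equianharmonic elliptic curve. Covers of other degrees are treated in \cite{cc,kul,tok,acl2}. These results do not limit the dimension of the Albanese variety. Bounds are available for curves with nodes and cusps, where they are linear in the degree \cite{cl,kl}, and for arrangements of lines with double and triple points \cite{ps}.

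Our main result says that the failure of de Franchis' theorem is bounded by an absolute constant.

\begin{theorem}\label{thm-main}
There is a constant $C$ with the following property. Let $B$ be a complex curve and let $Y$ be a smooth projective equivariant model of a cyclic extension $w^N=F$ of degree $N$ of $\CC(B)(t)$. Assume that
\begin{enumerate}
\item $N\le3$, or
\item $F\in\CC(B)[t]$ is square-free and $N\notin\{4,6,10\}$.
\end{enumerate}
Let $\chi$ be a faithful character of the covering group. If $\dim H^1(Y,\CC)_\chi>C$, then there is an equivariant fibration $g\colon Y\to Z$ onto a curve such that $H^1(Y,\CC)_\chi=g^*H^1(Z,\CC)_\chi$.
\end{theorem}

In particular, \emph{a cyclic triple plane of Albanese dimension two has irregularity at most $C$}. In the language of \cite{acl} we obtain the following.

\begin{theorem}\label{thm-depth}
Let $U$ be the complement of a reduced plane curve with $m$ irreducible components and arbitrary singularities. Let $\chi$ be a character which is non-trivial on every meridian. Assume that $\chi$ has order three, or that it sends all meridians to the same root of unity, of order $N\notin\{4,6,10\}$. If $d(\chi)>C$, then there is a marked orbifold pencil $(U,\chi)\to(\cC,\rho)$ with
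$$d(\chi)=d(\rho).$$
Moreover $d(\chi)\le\max(C,m)$. Hence every root of order $N\notin\{1,4,6,10\}$ of the Alexander polynomial has multiplicity at most $\max(C,m)$.
\end{theorem}

As in \cite{cl}, depth controls Mordell--Weil ranks. Bounds for elliptic threefolds of Kodaira dimension zero can be found in \cite{gmpsw}. The next statement has no restriction on the Kodaira dimension.

\begin{cor}\label{cor-mw}
Let $E_f$ be the elliptic curve $v^2=u^3+f^2$.
\begin{enumerate}
\item If $f\in\CC(x,y)^*$ and $E_f(\CC(x,y))$ has rank greater than $2C$, then $E_f$ and all these points descend to a subfield $\CC(s)$.
\item If $f\in\CC(t)^*$ and $E_f(\CC(t))$ has rank greater than $2C$, then $E_f$ descends to a subfield $\overline\QQ(s)$.
\end{enumerate}
\end{cor}

The orders $4$, $6$ and $10$ remain open (see section~\ref{sec-examples}), and we do not compute a value for $C$.

The proof examines the osculating spaces of the Albanese image. Their dimensions grow at most linearly. This makes the branch curve invariant under a web of small degree with two or three directions (section~\ref{sec-osc}). With three directions, the integrals of the holomorphic forms are tied to an Euler--Darboux system, and a second count of degrees gives a contradiction (section~\ref{sec-three}). With two directions they solve an Euler--Poisson--Darboux equation, which is ruled out by Schwarz's list and a theorem of Loray, Pereira and Touzet (section~\ref{sec-two}).

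Several of the tools are classical. Laplace transformations and the integral representations in section~\ref{sec-three} come from the theory in \cite{darboux}. The normalization of a $3$-web is the usual one of web geometry \cite{pp}. Treating functions of small height as constants is borrowed from the Nevanlinna theory of differential equations \cite{laine}.

\section{Preliminaries}

\subsection{Eigenforms on ruled surfaces}
Let $k$ be an algebraic closure of $\CC(B)$, let $\tau\in k\setminus\CC$, and put $L=k(t)$. This field has commuting derivations $\partial=\partial/\partial t$ and $\delta=\partial/\partial\tau$. A place $p$ of $L/k$, or of a finite extension, corresponds to a curve $\Gamma_p$ on a surface. We write $z$ for a local parameter, and we may compute in analytic coordinates at a general point of $\Gamma_p$. If $p\in k$ we take $z=t-p$, which is killed by $\delta_p=\delta+(\delta p)\partial$.

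Let $D\subset k$ be a set of $n\ge1$ points with rational exponents $a_p\in(0,1)$ such that $A=\sum a_p\in\ZZ$. Put $a_p=0$ for $p\notin D$ and $G=\prod_{p\in D}(t-p)^{a_p}$. We assume that
\begin{equation}\label{eq-hyp}
\text{all }a_p\in\{\tfrac13,\tfrac23\},\qquad\text{or all $a_p$ equal one number }a\ge\tfrac5{14}\qquad(p\in D).
\end{equation}
Thus $A\ge n/3$. Let $V$ be a $\CC$-vector space of closed forms in $G\,(L\,dt+L\,d\tau)$ which are regular outside $D$ and belong to $d(z^{a_p}k[[z]])$ at each $p\in D$. A form in $V$ is determined by its $dt$-coefficient. This coefficient is $G/\prod_{D}(t-p)$ times a polynomial of degree less than $n$.

\begin{theorem}\label{thm-forms}
If $r=\dim V$ exceeds an absolute constant, and the $dt$-coefficients of a basis of $V$ are linearly independent over $k$, then $\omega\wedge\omega'=0$ for all $\omega,\omega'\in V$.
\end{theorem}

The independence assumption gives $r\le n$. Sections~\ref{sec-osc}--\ref{sec-two} contain the proof of this theorem.

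\subsection{Conventions}
Suppose that Theorem~\ref{thm-forms} is false. We fix a sequence of counterexamples with $r\to\infty$, and a non-principal ultrafilter on its indices. All statements and limits are taken along this ultrafilter, and the constants in $O(\cdot)$ do not depend on the index.

We only use extensions $L'/L$ of bounded degree with $o(n)$ ramified places. Sums over places of $L'$ carry the weight $1/[L':L]$. The \emph{height} of a projective point is $h(x_0:\dots:x_m)=-\sum_p\min_i\ord_px_i$, and $h(x)=h(1:x)$. A subspace of $V^*\otimes L$ is identified with the saturated subbundle of $V^*\otimes\cO_{\PP^1_k}$ that it spans. Its height is minus its degree, and is non-negative.

\subsection{Results from differential algebra}\label{sec-quoted}
We shall use the following four theorems.

\emph{Ostrowski's theorem} \cite{kolchin}. Suppose that elements $\varphi_i$ of an extension of a differential field $\mathcal K$, with no new constants, have their derivatives in $\mathcal K$ and are algebraically dependent over $\mathcal K$. Then a non-trivial combination of the $\varphi_i$ with constant coefficients lies in $\mathcal K$.

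\emph{Poincar\'e's theorem} \cite{matsuda}. Let $K$ be an algebraically closed differential field of characteristic zero. Suppose that its derivation $\partial$ extends to a function field of genus one over $K$ and preserves all the valuation rings. Then this field is $K(x,y)$, where $y^2=4x^3-g_2x-g_3$, the $g_i$ are constants, and $\partial x/y\in K$.

\emph{Schwarz's list} \cite{kimura}. If the Riccati equation of an irreducible hypergeometric system has an algebraic solution, then at least two of the three exponent differences lie in $\frac1{60}\ZZ$.

\emph{Irregular connections} \cite[Theorem~E]{lpt}. Consider a flat meromorphic connection of rank two on a projective manifold, whose projectivization is irregular. Up to projective birational equivalence, either it is pulled back from a curve, or on a generically finite cover it becomes diagonal or takes the form $d+\left(\begin{smallmatrix}0&\omega\\0&0\end{smallmatrix}\right)$.

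\section{Osculating bundles and invariant webs}\label{sec-osc}

\subsection{Linear growth}
Let $\varphi$ be a primitive of the tautological $V^*$-valued form, and put $\psi_0=1/G$ and $\psi=\varphi/G$. Define
$$M_j=\langle G^{-1}\partial^i\delta^l\varphi: 1\le i+l\le j\rangle\subset V^*\otimes L,$$
with rank $\rho_j$ and height $d_j$. We have $\rho_1=2$. The ranks increase strictly until they reach $r$, because a subspace stable under $\partial$ and $\delta$ is defined over $\CC$.

The operators of order at most $j$ form a trivial bundle on $\PP^1_k$ with basis $\partial^i\delta^l$. The map $T\mapsto T\psi_0/\psi_0$ sends this bundle onto $\cO(jD)$. Its kernel $\cN_j$ has degree $-jn$.

\begin{lemma}\label{lem-growth}
The rule $T\mapsto T\psi$ defines a generically surjective morphism $\cN_j(A)\to M_j$. Hence
$$d_j\le jn-\rho_jA,\qquad \rho_j\le3j.$$
If an operator $T$ of height $h$, over $L$ or a finite extension, satisfies $T\psi_0=0$, then either $T\psi=0$ or $T\psi$ spans a line of height at most $h-A$.
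\end{lemma}

\begin{proof}
If $T\psi_0=0$, then $T\psi$ does not depend on the constant of integration. At $p\in D$ this constant can be chosen so that $\psi$ is regular. At the other finite places $\psi$ is regular, and at infinity it vanishes to order $A$. This gives the morphism and the last assertion. The operators $G^{-1}\partial^i\delta^lG$ show generic surjectivity. Subbundles of $\cN_j$ have non-positive degree, so its quotients have degree at least $-jn$.
\end{proof}

\subsection{The web of a filtration}
Let $B_1\subset M_2$ have rank at most three and height at most $H$. Put $B_{j+1}=B_j+\partial B_j+\delta B_j$ and $\gr_jB=B_j/B_{j-1}$. The derivations induce commuting $\cO$-linear maps $\gr_jB\to\gr_{j+1}B$. When these two bundles have the same rank $c$, set
$$Q_j(x,y)=\det(x\delta+y\partial\colon\gr_jB\to\gr_{j+1}B).$$
We view $Q_j$ as a form of degree $c$ on tangent vectors, that is, as a web. Its coefficients are sections of a line bundle of degree
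$$\deg Q_j:=\deg\gr_{j+1}B-\deg\gr_jB.$$
We treat them as polynomials in $t$ and \emph{keep their common factor}, the content. Since $\partial$ vanishes at infinity,
\begin{equation}\label{eq-degzero}
\deg Q_j=0\ \Longrightarrow\ Q_j\in k\,x^c.
\end{equation}
For a binary form $Q$ we write $Q^\sharp=Q(\partial,-\delta)$, with the coefficients on the left. Its symbol is the product of the roots of $Q$, regarded as vector fields.

\begin{lemma}\label{lem-web}
Suppose that $\gr_jB\ne0$ for $j\le r/4$. Every interval in $[1,r/4]$ of length comparable to $r$ has a subinterval of comparable length on which $\gr_jB$ has constant rank $c\le3$ and $Q_j\ne0$. For some $j$ in it, $\deg Q_j+\deg Q_{j+1}=O(H/r)$.
\end{lemma}

\begin{proof}
The rank of $B_j\subset M_{j+1}$ is at most $3j+3$. So each generator of $\gr B$ is killed by a form in $\partial,\delta$ of degree at most six, and $\gr B$ is killed by a form of degree at most $18$. A general linear form therefore maps $\gr_jB$ generically onto $\gr_{j+1}B$ for $j\ge18$. From there on the ranks are bounded and non-increasing, which gives the subinterval.

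The space $B_1$ is spanned by polynomial vectors of degree at most $H$, and differentiation does not raise degrees. Thus the heights of the $B_j$ lie between $0$ and $rH$. On the subinterval they form a concave sequence with second differences $-\deg Q_j$. The sum of $\deg Q_j$ over its middle third is therefore $O(H)$.
\end{proof}

We say that $D$ is \emph{invariant} under $Q$ if $Q(\delta_p)$ vanishes at $p$ for every $p\in D$.

\begin{lemma}\label{lem-invariant}
If $M_1\subset B_1$, then $D$ is invariant under the webs $Q_j$ of Lemma~\ref{lem-web}.
\end{lemma}

\begin{proof}
Complete at $p\in D$, put $a=a_p$, and choose $\varphi$ with $z^{-a}\varphi\in V^*\otimes k[[z]]$. This vector is not in $B_{j-1}$. Otherwise its components would be dependent over $L$, and by Ostrowski's theorem a non-zero form in $V$ would have a primitive in $L(G)$. That primitive would have no poles and would vanish at $p$, which is impossible.

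Write $z^{-a}\varphi=T+z^eS$, with $T\in B_{j-1}$, $e\ge0$, and $S$ primitive modulo $B_{j-1}$. The operators $z\partial+a$ and $\delta_p$ send $z^{-a}\varphi$ into $M_1$. Therefore
$$S'=(e+a)S+z\partial S\in B_j,\qquad\delta_pS\in B_j.$$
The class of $S'$ in the fibre of $\gr_jB$ at $p$ is non-zero. It is killed by $\delta_p$, because $\delta_pS'=(e+a)\delta_pS+z\partial\delta_pS\in B_j+zB_{j+1}$.
\end{proof}

Apply the two lemmas to $B_1=M_1$ and $H=n$. We get an interval $I$, a rank $c$, and a web $Q$ of degree $O(n/r)$ leaving $D$ invariant. Together with $L$ in degree zero, $\gr M$ is a quotient of $L[\partial,\delta]$, the commutative ring of symbols. By the Cayley--Hamilton theorem and a comparison of ranks, its ideal consists of the multiples of $Q^\sharp$ in the degrees belonging to $I$, once we discard the first few. In lower degrees the ideal is then contained in $(Q^\sharp)$.

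\begin{prop}\label{prop-cases}
One of the following holds.
\begin{enumerate}
\item The web $Q$ has two distinct roots, $c=2$, and $\rho_2=4$.
\item The web $Q$ has three distinct roots, $c=3$, $\rho_2=5$, and $\rho_3=8$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $Q$ has only one root. Then $D$ is invariant under a linear form $l$ of degree $o(n)$. The operator $l^\sharp-l^\sharp\psi_0/\psi_0$ has height $o(n)$ and kills $\psi_0$. It kills $\psi$ by Lemma~\ref{lem-growth}, contradicting $\rho_1=2$.

Suppose that $Q$ has exactly two distinct roots. Let $\sigma$ be a non-zero quadratic form of least degree $e$ leaving $D$ invariant. The map $T\mapsto T\psi_0/\psi_0$ sends $\cO(-e)\sigma^\sharp\oplus\cO\partial\oplus\cO\delta\oplus\cO$ into $\cO(D)$. Its kernel has rank three and degree at least $-e-n$. Let $B_1\supset M_1$ be the space spanned by the image of this kernel in $M_2$.

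If $B_1$ has rank two, we are in case (1). If it has rank three, its height is at most $e+n-3A\le e$. The two lemmas, applied inside $I$, give a web $Q'$ of degree $O(e/r)$ leaving $D$ invariant. Since $M_j\subset B_j\subset M_{j+1}$, the square of $Q^\sharp$ kills $\gr B$ in this range. Hence $Q'$ has at most two distinct roots. Keeping its content and adjusting the multiplicities of its roots, we obtain a quadratic form leaving $D$ invariant. So $e\le\deg Q'=O(e/r)$, and $\deg Q'=0$. By \eqref{eq-degzero}, $Q'(\delta_p)\ne0$, a contradiction.

Suppose finally that $Q$ has three distinct roots. Then $\rho_2=5$ and $\rho_3\in\{8,9\}$. If $\rho_3=9$, Lemma~\ref{lem-growth} gives $d_3=0$. Then $M_3$ is defined over $k$, so $\partial M_3\subset M_3$ and $\gr_4M$ has rank at most one. This contradicts $c=3$.
\end{proof}

\section{Webs with three directions}\label{sec-three}

In this section we exclude case (2) of Proposition~\ref{prop-cases}. Let $P$ be the operator of order three which kills $\psi_0$ and $\psi$. By a comparison of ranks, every operator of order at most $\max I$ which kills both is a left multiple of $P$.

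\subsection{Functions of small height}

\begin{lemma}\label{lem-small}
We have $h(P)=o(n)$ and $A=n/3+o(n)$.
\end{lemma}

\begin{proof}
For $2\le j\le\max I$ a general linear form is generically an isomorphism $\gr_jM\to\gr_{j+1}M$, so $\deg\gr_jM$ is non-decreasing. Since $d_j\ge0$ and $d_2\le2n$, we get $\deg\gr_2M\le\deg\gr_3M=O(n/r)$.

Let $l_1=n-2A-d_1$ and $l_2=2n-5A-d_2$ be the colengths of $\cN_j(A)$ in $M_j$. We claim that $l_1\le2(l_2-l_1)$. At a given place, some primitive $T\in\cN_1(A)$ has image divisible by $z^l$, where $l$ is at least half of the local contribution to $l_1$. The images of $\partial T$ and $\delta T$ in $\gr_2M$ are then divisible by $z^l$. On the other hand $\partial T$ is primitive in $(\cN_2/\cN_1)(A)$. This is clear outside $D$. At $p\in D$ it follows because the symbols of $\cN_1$ and $\cN_2$ have bases $\delta_p,z\partial$ and $\delta_p^2,\delta_p\partial,z\partial^2$. The claim follows.

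Now $\deg\gr_2M=(l_2-l_1)+(3A-n)$, so $l_1$, $l_2$ and $3A-n$ are $o(n)$. The image of $\cN_3(A)$ in $M_3$ has degree $8A-3n+h(P)$. Hence $h(P)\le3n-8A-d_3\le l_2+\deg\gr_3M$.
\end{proof}

Consider sequences of functions of bounded degree over $L$, modulo the ultrafilter. Those of height $o(n)$ form an algebraically closed differential field $K$. Put $\Omega_K=K\,dt+K\,d\tau$. We may take the coefficients of $P$ in $K$.

Over the splitting field of $Q$, and after discarding $o(n)$ places, $D$ splits into $D_1,D_2,D_3$ according to which root is tangent to $\Gamma_p$. The exponent there is $1/3$. Let $n_i=\#D_i$. Until the end of the next subsection, ``on $D_i$'' means at all but $o(n)$ of its points. A function is \emph{$K$-valued} on $D_i$ if it agrees there with an element of $K$. Zeros and poles of total order $o(n)$ are ignored. Thus a function without poles lies in $K$.

\begin{lemma}\label{lem-transport}
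For $T\in K[\partial,\delta]$ of order $J$ there are $\kappa_j\in K$ such that $T\psi_0=\sum_{j\le J}\kappa_j\partial^j\psi_0$ on $D_i$, to any fixed order in $z$. The $\kappa_j$ depend $K$-linearly on $T$. Moreover $n_i=n/3+o(n)$.
\end{lemma}

\begin{proof}
Here $\partial^{-1}$ is the inverse of $\partial$ on $z^{-1/3}k((z))$. If the $i$-th root is $\partial$, then $D_i$ is empty. Otherwise it is $\xi_i\in\delta+K\partial$. As the root is simple, Hensel's lemma in $K((\partial^{-1}))[\delta]$ gives
$$P=P'\,(\xi_i-\kappa-\kappa'\partial^{-1}-\cdots).$$
The symbol of $P'$ does not vanish on $dz$ along $D_i$, so $P'$ lowers the order of any series in $z^{-1/3}k((z))$ by exactly two. Truncating the factorization at an arbitrary fixed order, we obtain
\begin{equation}\label{eq-transport}
\xi_i\psi_0=\kappa\psi_0+\kappa'\partial^{-1}\psi_0+\cdots\qquad\text{on }D_i.
\end{equation}
The first assertion follows by iteration.

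The operators of order at most $J$ modulo left multiples of $P$ form a space of dimension $3J$. If $j_1+j_2+j_3=1$ and $J$ is large, then $\sum(J-j_i)=3J-1$ linear conditions ensure that $T\psi_0/\psi_0$ has order at least $-j_i$ on each $D_i$. Take a non-zero solution $T$. Then $T\psi_0\ne0$, since otherwise $T\psi=0$ by Lemma~\ref{lem-growth}. Hence $\sum j_in_i\ge-o(n)$ for all such triples, and the $n_i$ agree up to $o(n)$.
\end{proof}

\subsection{A Riccati equation}
Define the three foliations by forms $\eta_i\in\Omega_K$ with $\eta_1+\eta_2+\eta_3=0$. There is $\gamma\in\Omega_K$ with $d\eta_i=\gamma\wedge\eta_i$ for all $i$. Put $\nabla=d+\gamma$. Below, $(i,j,l)$ is a cyclic permutation of $(1,2,3)$.

Using differentials of the third kind, choose functions $y_i$ with simple poles on $D_i$, and no other poles, such that $y_i\eta_i-d\log z$ is regular on $D_i$. Then $d(y_i\eta_i)$ has no poles. So there are functions $y_i'$, with poles only on $D_i$, such that
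\begin{equation}\label{eq-y}
\nabla y_i\in y_i'\eta_i+\Omega_K,\qquad d\log\psi_0\in-\tfrac13\textstyle\sum y_i\eta_i+\Omega_K.
\end{equation}
By \eqref{eq-transport} there is $w_i\in y_j-y_l+K$ such that $w_i$ vanishes on $D_i$ and $dw_i$ is $K$-valued there. Since $\nabla w_i\in y_j'\eta_j-y_l'\eta_l+\Omega_K$, both $y_j'$ and $y_l'$ are $K$-valued on $D_i$. Note also that $w_1+w_2+w_3\in K$.

\begin{lemma}\label{lem-u}
There is a unique function $u$ of height $n/3+o(n)$ with values $0,\infty,-1$ on $D_1,D_2,D_3$.
\end{lemma}

\begin{proof}
The ratio of two such functions lies in $K$ and equals $1$ on $D_3$. This gives uniqueness.

On $D_i$ the double poles of $y_i'$ and $w_jw_l$ both agree with that of $-y_i^2$. So $h_i=y_i'-w_jw_l$ has at most simple poles, all on $D_i$, and is $K$-valued on $D_j$ and on $D_l$. Suppose that some $h_i\notin K$. Counting zeros and poles, we see that it has a pole on $D_i$ and that its two values differ. A M\"obius transform of $h_i$ is then the required function.

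Suppose that all $h_i\in K$. Then each $dw_i$ is a quadratic polynomial in $w_1,w_2$ with coefficients in $\Omega_K$. The product $w_1w_2w_3$ has simple poles with $K$-valued residues, so
$$w_1w_2w_3\in\lambda y_1+Kw_1+Kw_2+K\qquad(\lambda\in K).$$
If $\lambda=0$, this is a cubic relation between $w_1$ and $w_2$. If $\lambda\ne0$, apply $\nabla$. The two components of the result are relations whose leading forms are multiples of $w_1^2w_2w_3$ and $w_1w_2^2w_3$ by non-zero constants.

In both cases $W=(w_1,w_2)$ is a generic point of an irreducible curve $Z/K$ whose leading form divides that of $w_1w_2w_3$. On $D_i$ the point $W$ specializes to the point $P_i$ at infinity in the direction $w_i=0$. Hence $Z$ is a cubic. If it is rational, let $u$ be the coordinate with values $0,\infty,-1$ at the $P_i$. Its height is correct because $w_1$ has degree two on $Z$ and height $2n/3+o(n)$.

It remains to show that $Z$ cannot be smooth. The derivation $\partial$ preserves $K[w_1,w_2]$. It also preserves the local ring at $P_i$, where $d(1/w_j)$ takes the value $-\eta_i$. By Poincar\'e's theorem, $Z$ is a constant elliptic curve with invariant form $\varpi$, and the logarithmic derivative $\ell(W)=\varpi(\partial W)$ lies in $K$. Evaluating in the local parameter $1/w_j$ gives
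$$\ell(P_i)-\ell(W)=\res_{P_i}(w_j\varpi)\,\eta_i(\partial).$$
The residue theorem, applied to the forms $w_j\varpi$, shows that these three residues are equal. Therefore $\ell(P_1+P_2+P_3-3W)=0$, and $P_1+P_2+P_3-3W$ is a constant point. So $W\in Z(K)$, a contradiction.
\end{proof}

Modulo $\Omega_K$ we have $d\log u\equiv y_1\eta_1-y_2\eta_2$ and $d\log(u+1)\equiv y_3\eta_3-y_2\eta_2$. Comparing the two resulting expressions for $du$, we find
$$uy_1\equiv y_2\equiv-(u+1)y_3\pmod{K+Ku}.$$
Thus $y_2+y_3$ is $K$-valued on $D_1$. So is $y_2-y_3$, and hence $y_2$ has a value $\kappa\in K$ there. The function $(y_2-\kappa)/u$ has no poles, so $y_2\in K+Ku$. It follows that all $y_i\in K(u)$ and that
\begin{equation}\label{eq-riccati}
du=(1+u)\vartheta_1+u(1+u)\vartheta_2-u\vartheta_3,\qquad\vartheta_i\in K^*\eta_i.
\end{equation}
Since $u$ is transcendental over $K$, this equation is integrable:
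\begin{equation}\label{eq-mc3}
d\vartheta_i=\vartheta_i\wedge(\vartheta_l-\vartheta_j).
\end{equation}
By uniqueness, $u$ and the $\vartheta_i$ are defined over the splitting field of $Q$.

Lift \eqref{eq-riccati} to a flat linear system for triples $F=(F_1,F_2,F_3)$ with sum zero, where $u=F_1/F_2$. Let $F^*$ be a second local solution and put $x_i=F_i^*/F_i$. Then
\begin{equation}\label{eq-x}
u=-\frac{x_2-x_3}{x_1-x_3},\qquad\vartheta_i=\frac{(x_j-x_l)\,dx_i}{(x_i-x_j)(x_i-x_l)}.
\end{equation}
By \eqref{eq-y}, $d\log\psi_0+\frac13\sum d\log F_i\in\Omega_K$. Hence $P\psi_0/\psi_0$ is computed by a rational function of $u$ over $K$, which must vanish identically. Replacing $F$ by $F^*-sF$, we conclude that
\begin{equation}\label{eq-kernel}
P(\psi_0\varphi_s)=0\quad\text{for all }s\in\CC,\qquad\text{where }\varphi_s=\textstyle\prod_i(x_i-s)^{-1/3}.
\end{equation}

\subsection{A second count of degrees}
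From now on no zeros or poles are ignored. Let $q$ be $Q$ divided by its content, and let $e=1+h(q)$. Call a place \emph{exceptional} if it lies over infinity or over a zero of the discriminant of $q$, and \emph{ordinary} otherwise. Let $w_p$ be one plus the order of this discriminant. The sum of the $w_p$ over the exceptional places is $O(e)$.

Write locally $\vartheta_i=\lambda_i\eta_i$, with the triple $(\eta_i)$ regular and primitive. Equation \eqref{eq-mc3} reads
$$d\log\lambda_i\wedge\eta_i+d\eta_i=-(\lambda_j+\lambda_l)\,\eta_1\wedge\eta_2.$$
So the $\vartheta_i$ have poles of order $O(w_p)$ at every place.

Put $\e_p=1$ if $u(p)\in\{0,\infty,-1\}$, and $\e_p=0$ otherwise. Call an ordinary place \emph{bad} if some $\vartheta_i$ has a pole there, or if all $\vartheta_i$ are regular and non-zero there and $a_p\ne\e_p/3$. Let $m$ be the number of bad places. The $\vartheta_i$ have $O(e+m)$ poles, hence $O(e+m)$ zeros.

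By \eqref{eq-riccati}, $u$ takes the values $0,\infty,-1$ with multiplicity at most $\max_i\ord_p\vartheta_i+O(w_p)$. At an ordinary place where the $\vartheta_i$ are regular and non-zero, it takes them simply, and $\Gamma_p$ is then a leaf of the corresponding foliation. Counting these three fibres of $u$ gives $h(u)\le A+O(e+m)$.

Let $\xi$ be a vector field annihilated by $\eta_1-u\eta_2$. The direction of $F_2\eta_1-F_1\eta_2$ is symmetric in the three indices, so we can take $\xi$ over $L$. It is tangent to $\Gamma_p$ for all but $O(e+m)$ points of $D$. By Lemma~\ref{lem-growth}, the line
$$B_1=L\cdot G^{-1}\xi\varphi\subset M_1$$
has height $O(e+m)$.

Since $\xi$ is not a root of $q$, the map $\gr_jB\to\gr_jM$ is generically onto for $3\le j\le\max I$. Apply Lemma~\ref{lem-web} inside $I$. It gives two webs $Q_j,Q_{j+1}$ of the filtration $B$, both multiples of $q$, whose degrees are $O((e+m)/r)$.

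\begin{lemma}\label{lem-bad}
Every bad place is a zero of the content of $Q_j$ or of $Q_{j+1}$.
\end{lemma}

Granting this, $e-1+m=O((e+m)/r)$. Hence $e+m$ is bounded and $\deg Q_j=0$. This contradicts \eqref{eq-degzero} and excludes case (2).

\begin{proof}[Proof of Lemma~\ref{lem-bad}]
Let $p$ be an ordinary place at which neither content vanishes. We work near a general point of $\Gamma=\Gamma_p$. If $P(\psi_0\phi)=0$, then $T\psi\mapsto T(\psi_0\phi)$ defines a linear map $\Phi$ on $B_{j+2}$ which commutes with the derivations. We consider only $\phi$ for which $\Phi$ has values in $z^\epsilon\cdot\{\text{meromorphic germs}\}$, or such values plus $\log z$ times such values. In the absence of logarithms, let $o_i$ be the least order of $\Phi$ on the stalk of $B_i$.

\smallskip
(a) \emph{If $\Gamma$ is not a leaf and $\Phi\ne0$ on $B_j$, then $\epsilon\in\ZZ$ and no logarithm occurs.}

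Indeed $B_{j+1}=B_j+\delta_pB_j$ at $p$. So the values of $\Phi$ on a basis of $B_j$ satisfy $\partial\Phi=(A_0+A_1\delta_p)\Phi$ with regular matrices $A_i$. A non-zero solution without logarithms must have order zero. For a solution $\Phi_0+\Phi_1\log z$ with $\Phi_1\neq 0$, the solution $\Phi_1$ has order zero. Then $\Phi_0$ cannot have negative order, and nothing cancels the term $\Phi_1/z$.

\smallskip
(b) \emph{If $\Gamma$ is a leaf and $\epsilon\notin\ZZ$, then the solutions without logarithms with $o_j\ge o$, modulo those with $o_j>o$, form a $\CC$-space of dimension at most one.}

For a general vector field $\zeta$ we have $B_{i+1}=B_i+\zeta B_i$ at $p$ for $i=j,j+1$. Hence $o_{i+1}=o_i-1$. The leading coefficient of $\Phi$ is a linear form $\lambda$ on the fibre of $\gr_{j+1}B$ which vanishes on the image of $\delta_p$. As $\delta_p$ is a simple root, this image is complementary to the one-dimensional kernel of $\delta_p$. Let $S\in B_{j+1}$ span that kernel. Then $\lambda$ is determined by $\lambda(S)$. Taking leading coefficients in $\delta_pS\in B_{j+1}+z\zeta B_{j+1}$ gives a first-order linear differential equation for $\lambda(S)$ along $\Gamma$, which depends only on $o$. This proves (b).

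\smallskip
Consequently, for $\epsilon\notin\ZZ$, there is no space of solutions, of orders uniformly bounded below, on which a fixed Laurent coefficient of $G^{-1}\xi\phi$ spans an infinite-dimensional space of functions on $\Gamma$. Call such a space \emph{forbidden}.

At least two of the foliations are transverse to $\Gamma$. The corresponding $x_i$ are constant on leaves, so they extend meromorphically across $\Gamma$ and are non-constant on it. The third extends by \eqref{eq-x}. Assume now that $p$ is bad. There are three cases.

\emph{The $x_i$ are distinct on $\Gamma$.} Then the $\vartheta_i$ are regular, so $a_p\ne\e_p/3$, and $\varphi_s$ has order $\e_p/3$. The leading coefficient of $\xi\varphi_s$, as a function of $s$, has branch points which move along $\Gamma$. So the $\varphi_s$ span a forbidden space.

\emph{Exactly two of them agree on $\Gamma$,} say $x_1$ and $x_2$. Both are then non-constant on $\Gamma$, and $x_1-x_2$ vanishes simply because $dx_1\wedge dx_2$ does not vanish. For polynomials $g$, the integrals $\phi_g=\int_{x_1}^{x_2}g(s)\varphi_s\,ds$ are constant multiples of integrals over a Pochhammer contour. By \eqref{eq-kernel} they give solutions. Their exponent exceeds that of $\varphi_s$ by $1/3$. Their Laurent coefficients are linear differential operators applied to $g$ at $x_1|_\Gamma$, the first being multiplication by a non-zero function. In particular $\phi_1$ and $\phi_g$ with $g(s)=s$ are functionally independent, so $\xi$ does not kill all $\phi_g$. The first non-zero coefficient of $\xi\phi_g$ therefore has infinite rank in $g$. Hence either the $\varphi_s$ or the $\phi_g$ span a forbidden space.

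\emph{All three agree on $\Gamma$.} Then $\Gamma$ is not a leaf, and all differences $x_i-x_j$ vanish simply. The function $\varphi_s$ is single-valued in $s$ outside a small disc containing the $x_i$. For a fixed $s_0$, a turn around $\Gamma$ adds $\pm\oint g\varphi_s\,ds$ to the solution $\int_{x_1}^{s_0}g\varphi_s\,ds$, which has moderate growth. By Cauchy's formula $\xi\oint g\varphi_s\,ds\ne0$ for some $g$. So a logarithm occurs, contrary to (a).
\end{proof}

\section{Webs with two directions}\label{sec-two}

We now exclude case (1) of Proposition~\ref{prop-cases}, working over the splitting field $L'$ of $Q$. In this section a place is \emph{exceptional} if it lies over infinity or over a zero of the discriminant of $Q$, content included. We let $w_p$ be one plus the order of this discriminant. The sum of the $w_p$ over the exceptional places is $O(n/r)$.

\subsection{The Euler--Poisson--Darboux equation}
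At an ordinary place take first integrals $x,y$ of the two foliations as coordinates. Since $\rho_2=4$, we have a Laplace equation
\begin{equation}\label{eq-laplace}
\varphi_{xy}=\alpha\varphi_x+\beta\varphi_y.
\end{equation}
The forms $\alpha\,dy$ and $\beta\,dx$ do not depend on the choice of $x,y$ and are rational over $L'$.

The ordinary points of $D$ split into $D_x$, where we may take $z=x$, and $D_y$, where we may take $z=y$. Let $n_x,n_y$ be their numbers. At an ordinary place write
$$\iota_x=\ord\varphi_x=a_p-1_{D_x}+\e_x,\qquad\iota_y=\ord\varphi_y=a_p-1_{D_y}+\e_y.$$
Then $\e_x,\e_y\ge0$, and $\e_y\le\e_x$ on $D_y$. Let $S_x,S_y\subset M_1$ be the line subbundles spanned by the derivatives in the two directions. At any place let $s$ be the colength of $S_x\oplus S_y$ in $M_1$. A bar denotes the sum of a quantity over the places where it is defined.

\begin{lemma}\label{lem-tower}
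We have $\bar\e_x+\bar s\le n_x-A+o(n)$, and likewise for $y$. In particular $\bar s\le n/6+o(n)$.
\end{lemma}

\begin{proof}
We have $\deg S_x\ge A-n_x+\bar\e_x-o(n)$. Let $T_j$ be spanned by $M_1$ and the derivatives of order at most $j$ in the $x$-direction. It has rank $j+1$ for $j\le\max I$. By \eqref{eq-laplace}, differentiation in the $x$-direction induces non-zero maps
$$M_1/S_y\to T_2/T_1\to T_3/T_2\to\cdots,$$
each with $O(n/r)$ poles. Hence
$$0\ge\deg T_j\ge-n+(j-1)(\deg S_x+\bar s)-O(j^2n/r).$$
Take $j=\lfloor\sqrt r\rfloor$. For the last assertion, add the two inequalities.
\end{proof}

\begin{prop}\label{prop-epd}
There are $b,b'$ among the exponents allowed by \eqref{eq-hyp} such that $b\beta_y=\alpha\beta=b'\alpha_x$.
\end{prop}

\begin{proof}
The $y$-derivative of a local generator of $S_x$ is a regular section of $M_1$, and so is the $x$-derivative of a generator of $S_y$. At an ordinary place this gives
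\begin{equation}\label{eq-local}
\begin{aligned}
\alpha&=\iota_x\,z_y/z+O(z^{-s}),&\qquad\beta&=O(z^{\iota_x-\iota_y-s}),\\
\beta&=\iota_y\,z_x/z+O(z^{-s}),&\alpha&=O(z^{\iota_y-\iota_x-s}).
\end{aligned}
\end{equation}
Consider the rational $2$-form $R_b=(b\beta_y-\alpha\beta)\,dy\wedge dx$. Let $D_y^b$ be the set of points of $D_y$ with exponent $b$. We claim that at ordinary places
\begin{equation}\label{eq-R}
\ord R_b\ge1_{D_y^b}-2(\e_y+s).
\end{equation}

By \eqref{eq-local}, $\alpha\beta=O(z^{-2s})$. If $s\ge1$, also $\beta_y=O(z^{-2s})$. If $s=0$, then $\beta_y$ has at most a double pole, and has none unless $p\notin D$, $\e_y\ge1$ and $z_x\ne0$ on $\Gamma_p$. This proves \eqref{eq-R} except on $D_y^b$ with $\e_y=0$. There, if $s\ge1$, we have $\beta=O(z^{1-s})$ and $\alpha=O(z^{-s})$, which suffices. If $s=0$, then $\beta=O(y^{1+\e_x})$ and $\alpha=(b+\e_x)/y+O(1)$, so $R_b$ vanishes.

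At exceptional places the same argument, with rational vector fields in place of $\partial_x,\partial_y$, bounds the poles of $\alpha\,dy$ and $\beta\,dx$ by $s+O(w_p)$, and those of $R_b$ by $2s+O(w_p)$. A non-zero $2$-form has total order $o(n)$. By Lemma~\ref{lem-tower},
\begin{equation}\label{eq-count}
R_b\ne0\ \Longrightarrow\ \#D_y^b\le2(n_y-A)+o(n).
\end{equation}

If all exponents equal $a\ge5/14$, then $n_y\le n-A+o(n)$ and \eqref{eq-count} forces $R_a=0$. The other identity follows by symmetry.

Let the exponents be $1/3$ and $2/3$, so that $3A-n$ points have exponent $2/3$. Suppose that one of the two identities fails for the value $1/3$, say $R_{1/3}\ne0$. Then \eqref{eq-count} becomes
$$\#D_x^{2/3}+(n_x-A)\le o(n).$$
So $\bar\e_x+\bar s=o(n)$, and the symmetric form of \eqref{eq-count} gives $\alpha_x=3\alpha\beta$.

Up to $o(n)$, the form $\alpha\,dy$ now has $n_y$ poles and vanishes on $D_x$. It also vanishes to order $3\e_y\ge3$ at each pole of $R_b$, by \eqref{eq-local} and $\alpha_x=3\alpha\beta$. Hence $R_b$ has at most $\frac23(n_y-n_x)+o(n)\le n_y/3+o(n)$ poles. Choosing $b$ with $\#D_y^b\ge n_y/2$ gives $R_b=0$.
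\end{proof}

Note that $b=b'$ or $b+b'=1$. Put $\theta_1=-\beta\,dx/b'$, $\theta_2=\alpha\,dy/b$ and $\theta=\theta_1-\theta_2$. The $\theta_i$ are non-zero by \eqref{eq-local} and Lemma~\ref{lem-tower}. The proposition says that
\begin{equation}\label{eq-mc2}
d\theta_1=d\theta_2=\theta_2\wedge\theta_1,
\end{equation}
so $\theta$ is closed. The dual vector fields satisfy $[\xi_1,\xi_2]=\xi_1+\xi_2$. For $\omega=f_1\theta_1+f_2\theta_2\in V$, equation \eqref{eq-laplace} becomes the Euler--Poisson--Darboux system
\begin{equation}\label{eq-epd}
\xi_2f_1=(b-1)f_1-b'f_2,\qquad\xi_1f_2=bf_1+(1-b')f_2.
\end{equation}

By \eqref{eq-mc2} the $\theta_i$ have poles of order $O(w_p)$, and at most simple poles at ordinary places. Let $\mu_p\in\CC$ be the residue of $\theta$. At an ordinary place, $\mu_p=-\ord\theta_i$ for any $i$ such that $\Gamma_p$ is not a leaf of $\theta_i$. So $\mu_p$ is an integer and $\mu_p\le1$. If $\Gamma_p$ is a leaf of one of the forms, then the other has no pole, and $\mu_p\le0$. If $s=0$, then \eqref{eq-local} gives $\mu_p\le0$, and more precisely
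\begin{equation}\label{eq-mu}
\mu_p=-\iota_x/b\ \text{ on }D_y,\qquad\mu_p=-\iota_y/b'\ \text{ on }D_x.
\end{equation}
Thus the ordinary residues add up to at most $-n+2\bar s+o(n)$. By the residue theorem,
\begin{equation}\label{eq-large}
\sum_{p\text{ exceptional}}\re\mu_p\ge\tfrac23n-o(n).
\end{equation}

\subsection{Simple poles with large residue}

\begin{prop}\label{prop-regular}
The sum of $\max(\re\mu_p,0)$ over the exceptional places where $\theta$ has a simple pole is $o(n)$.
\end{prop}

\begin{proof}
It suffices to consider places with $\re\mu_p\ge C_1w_p$, for a large absolute constant $C_1$. Fix one, and write $\mu=\mu_p$, $w=w_p$ and $\zeta=z\,\partial/\partial z$.

\smallskip
\emph{Step 1: a symmetry.} The equation $dX+X\theta=\theta_1$ has a solution $X\in k((z))$ of order at least $-O(w)$. Indeed, its $\zeta$-component can be solved recursively because $\re\mu$ is large. By \eqref{eq-mc2} the error $g\,d\tau$ then satisfies $\zeta g+\theta(\zeta)g=0$. A non-zero $g$ would have order $-\mu$, so $g=0$.

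The derivation $E=X\xi_1+(X-1)\xi_2$ kills $X$ and commutes with $\xi_1$ and $\xi_2$. So it acts on the formal solutions of \eqref{eq-epd}. Put $F_1=Xf_1$ and $F_2=(X-1)f_2$. The system takes the form
\begin{equation}\label{eq-E}
\begin{aligned}
dF_1&=\Bigl(\theta+\frac{dX}{X}\Bigr)EF_1+b\,\frac{dX}{X}F_1-b'\frac{dX}{X-1}F_2,\\
dF_2&=\Bigl(\theta+\frac{dX}{X-1}\Bigr)EF_2-b\,\frac{dX}{X}F_1+b'\frac{dX}{X-1}F_2.
\end{aligned}
\end{equation}
Evaluated on $\zeta$, the two forms in parentheses are units and the other coefficients are regular. The forms in parentheses are $\theta_1/X$ and $\theta_2/(X-1)$, so the pairs $F=(F_1,F_2)$ coming from $V$ have order at least $-O(w)$.

Thus $E$ acts on solutions through a $k$-linear operator which preserves the $z$-adic filtration. Its eigenvalues on the graded piece of order $j$ are
\begin{equation}\label{eq-eigen}
\frac j\mu,\ \frac{j-bl}{\mu+l}\quad\text{or}\quad\frac j\mu,\ \frac{j-b'l}{\mu+l}\quad\text{or}\quad\frac j{\mu-l},\ \frac{j+(b+b')l}{\mu-l}.
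\end{equation}
The three cases are those in which $X$, $X-1$ or $1/X$ vanishes to order $l\ge0$, and in the last one $l=O(w)$.

The real parts of these eigenvalues are at least $-1$ and tend to $+\infty$. Each eigenvalue occurs at most twice. Hence $F$ is a convergent sum $\sum F_\nu$ with $(E-\nu)^2F_\nu=0$. The spectral projectors are limits of polynomials in $E$ with complex coefficients, so every $F_\nu$ is a solution. By \eqref{eq-E} the solutions killed by $E-\nu$ form a $\CC$-space of dimension at most two. Those killed by $(E-\nu)^2$ therefore form a space of dimension at most four.

\smallskip
\emph{Step 2: the leading eigenvalue.} Order $\CC$ lexicographically by real and imaginary part. For $0\ne\omega\in V$ let $\nu$ be the least eigenvalue with $F_\nu\ne0$. We claim that
\begin{equation}\label{eq-nu}
\nu\in\ZZ\cup(\ZZ-b-b')\cup(\tfrac1{60}\ZZ-b)\cup(\tfrac1{60}\ZZ-b').
\end{equation}
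We may assume $\nu\ne0$. The functions $f_1,f_2,\xi_1f_1$ lie in a field of transcendence degree two over $\CC$, so they satisfy a polynomial relation. Among its non-zero homogeneous parts choose the one, of degree $d$, for which $d\nu$ is least.

Spectral expansions can be multiplied, and they are unique, since all $E$-derivatives of their terms tend to zero uniformly. The component of eigenvalue $d\nu$ of the relation therefore shows that the chosen homogeneous part vanishes on the $\nu$-components. Let $i\le1$ be maximal with $(E-\nu)^iF_\nu\ne0$, and apply $(E-d\nu)^{di}$. We obtain a non-zero solution $(g_1,g_2)$ of \eqref{eq-epd}, with $Eg_1=\nu g_1$ and $Eg_2=\nu g_2$, such that $g_1,g_2,\xi_1g_1$ satisfy a non-trivial homogeneous relation.

By \eqref{eq-epd}, $g_1\ne0$. So the functions $\varrho=g_2/g_1$ and
$$\frac{\xi_1g_1}{g_1}=\frac{\nu-(X-1)(b-1-b'\varrho)}{X}$$
are algebraically dependent over $\CC$. Since $X\notin\CC$, it follows that $\varrho$ is algebraic over $\CC(X)$.

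Replace $E$ by $\nu$ in \eqref{eq-E} and drop the scalar term $\nu\theta$. The result is a hypergeometric system in $X$ whose Riccati equation has an algebraic solution. Its exponents at $0,1,\infty$ are
$$\{0,\nu+b\},\qquad\{0,\nu+b'\},\qquad\{-\nu,-\nu-b-b'\}.$$
If it is reducible, a sum of three exponents, one from each point, is an integer. As $b,b'\notin\ZZ$, either $\nu$ or $\nu+b+b'$ is then an integer. Otherwise Schwarz's list applies. This proves \eqref{eq-nu}.

\smallskip
\emph{Step 3: a Wronskian.} Fix an integer $\Lambda\ge1$. By Steps 1 and 2, the forms whose leading eigenvalue has real part at least $\Lambda$ make up a subspace of $V$ of codimension at most $C_2\Lambda$, where $C_2$ is an absolute integer. By \eqref{eq-eigen} they satisfy $\ord\omega(\zeta)\ge\frac12\Lambda\re\mu$.

Choose once and for all a subspace of $V$ of dimension $\kappa=2C_2\Lambda$. Consider the Wronskian, with respect to $t$, of the polynomials which give the $dt$-coefficients of a basis. It is non-zero, of degree at most $\kappa n$. At each of our places it vanishes to order at least $\frac14\kappa\Lambda\re\mu_p-O(\kappa^2)$. There are $o(n)$ such places, so $\sum\re\mu_p\le4n/\Lambda+o(n)$. As $\Lambda$ is arbitrary, the proposition follows.
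\end{proof}

\subsection{Multiple poles}

\begin{proof}[End of the proof of Theorem~\ref{thm-forms}]
By \eqref{eq-large} and Proposition~\ref{prop-regular}, $\theta$ has a multiple pole. Take $0\ne\omega\in V$ and put $\eta=bf_1\theta_1-b'f_2\theta_2$. Equations \eqref{eq-mc2} and \eqref{eq-epd} give $d\eta+(b+b')\theta\wedge\eta=0$. So the equation
\begin{equation}\label{eq-affine}
df+\Omega f=\eta/G,\qquad\Omega=(b+b')\theta+d\log G,
\end{equation}
defines an irregular flat connection of rank two on a projective surface.

This equation has no algebraic solution. Otherwise, by taking a trace, it would have a solution $f\in L'$. Then $F=Gf$ is non-zero and $dF+(b+b')\theta F=\eta$. At an ordinary place, $\ord F$ is positive or equals $-(b+b')\mu_p$. Hence $\ord F\ge a_p$ there, except for possible simple poles at places outside $D$ with $s\ge1$. At a multiple pole of $\theta$ we have $\ord F\ge-O(w_p)$. At the other exceptional places the same bound holds unless $\ord F=-(b+b')\mu_p$. By Proposition~\ref{prop-regular}, $\sum\ord F\ge A-\bar s-o(n)>0$, which is absurd.

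So $f=\infty$ is the only invariant section of the projectivized connection, on any finite cover. In particular the connection does not become diagonal. It does not become unipotent either, because $\Omega$ has a multiple pole. By \cite{lpt} it is pulled back by a map $g$ onto a curve, which we may take with connected fibres. The invariant section descends to the curve. Therefore
$$\Omega=g^*\Omega_0+d\log f_0$$
for a rational form $\Omega_0$ on the curve and a rational function $f_0$.

The form $\Omega_0$ has a multiple pole, and the fibre of $g$ over it is bounded by the multiple poles of $\theta$. These have total order $o(n)$. So $g$ has degree $o(n)$ on the curve with function field $L'$.

At an ordinary point of $D$ with $s=0$, the residue of $\Omega$ is congruent to $\pm a_p$ modulo $\ZZ$. This follows from \eqref{eq-mu} if $b=b'$, and from $\mu_p\in\ZZ$ if $b+b'=1$. Hence $\Gamma_p$ lies in a fibre of $g$.

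Let $\varpi$ be the pull-back by $g$ of a non-zero form whose polar divisor has degree at most two. Apart from $o(n)$ poles, $\omega'\wedge\varpi$ has order at least $a_p$ at the points just considered, at least $a_p-1$ on the rest of $D$, and at least $0$ elsewhere, for every $\omega'\in V$. Its total order is at least $A-\bar s-o(n)\ge n/6-o(n)$, so it vanishes. All forms in $V$ are thus proportional to $\varpi$, a contradiction.
\end{proof}

\section{Orbifold pencils, depth, and Mordell--Weil ranks}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
For $j$ prime to $N$, with $0<j<N$, let $V_j$ be the space of holomorphic $1$-forms on $Y$ which transform like $w^j$. By Galois conjugation and Hodge symmetry,
$$\dim V_j+\dim V_{N-j}=\dim H^1(Y,\CC)_\chi=:d.$$
We claim that if $d$ is large, then for some $j$ all forms in $V_j+V_{N-j}$ are proportional.

If the cover is unramified on the generic fibre of the ruling, this is clear, since all holomorphic forms then vanish on the fibres. If $V_j$ and $V_{N-j}$ are both non-zero, then $V_j\wedge V_{N-j}$ consists of invariant holomorphic $2$-forms. These vanish because the quotient is ruled, and the claim follows. This is de Franchis' argument, and it covers $N=2$.

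Otherwise let $j$ be the largest integer below $N/2$ which is prime to $N$. Then $j/N=1/3$ if $N=3$, and $j/N\ge5/14$ if $N\notin\{3,4,6,10\}$. One of $V_j,V_{N-j}$ is zero. Let $V$ be the other, which has dimension $d$. For $N=3$ choose the coordinate $t$ so that infinity is not a branch point. In case (2), substitute for $t$ a general polynomial of degree $N$. This keeps $F$ square-free, makes its degree divisible by $N$, and does not affect independence or proportionality of forms.

Now $V$ is a space of the kind considered in Theorem~\ref{thm-forms}. Its restriction to a general fibre is injective: the cohomology class of the restriction is locally constant in the fibre, and a form in $V$ with zero $dt$-coefficient is zero. So the independence assumption holds, and Theorem~\ref{thm-forms} proves the claim.

By the theorem of Castelnuovo and de Franchis, $V_j+V_{N-j}$ is pulled back by a fibration $g\colon Y\to Z$ with connected fibres. The fibration is unique, hence equivariant. Thus one faithful eigenspace of $H^1(Y,\CC)$ comes from $Z$. Since $g^*$ is defined over $\QQ$, they all do.
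\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-depth}]
Let $Y$ be a smooth model of the cover defined by $\chi$. As $\chi$ is ramified along every component, $d(\chi)=\dim H^1(Y,\CC)_\chi$; see \cite[\S2]{acl} and \cite{sakuma}. Theorem~\ref{thm-main}, applied to a general pencil of lines, gives $g\colon Y\to Z$.

The covering group $\mu_N$ acts faithfully on $Z$, and $Z/\mu_N=\PP^1$. Since $Z$ has positive genus, $g$ is a morphism on the \'etale cover of $U$. It descends to a global quotient orbifold pencil $U\to\cC=[Z/\mu_N]$. This pencil is marked by the character $\rho$ which defines $Z$, and $d(\rho)=\dim H^1(Z,\CC)_\chi=d(\chi)$.

The cover $Z\to\PP^1$ has $d(\rho)+2$ branch points. Over each of them, the member of the pencil either contains a component of the curve or is multiple. At most two members are multiple. Indeed, the complement of the base points in $\PP^2$ is simply connected, and its fundamental group maps onto the orbifold group determined by the multiple members. Hence $d(\rho)\le m$. The statement on Alexander polynomials follows from \cite{lib}.
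\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-mw}]
We may assume that $f$ is not a cube. Points of $E_f$ correspond to $\mu_3$-equivariant maps from the cover $w^3=f$ to the curve $E_1$. If the rank is $2l$, there are $l$ such maps whose differentials are linearly independent eigenforms.

In case (1), Theorem~\ref{thm-main} shows that all equivariant maps factor through $Z$. We take for $s$ a coordinate on $Z/\mu_3$.

In case (2), let $Z\subset E_1^l$ be the image of the curve $w^3=f$. Spread out $f$ and the $l$ maps over a variety defined over $\overline\QQ$. If $Z$ is not defined over $\overline\QQ$, then the images vary in this family. Restricting to a suitable curve $B$, we obtain a cyclic triple cover of a ruled surface with $l>C$ independent eigenforms which are not all proportional. This contradicts Theorem~\ref{thm-main}. So $Z$ is defined over $\overline\QQ$, and we take for $s$ a coordinate over $\overline\QQ$ on the rational curve $Z/\mu_3$.
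\end{proof}

\section{Examples}\label{sec-examples}

\subsection{Both alternatives occur}
Take $3l$ smooth members of a general pencil of plane curves, and let $\chi$ send every meridian to $e^{2\pi i/3}$. The pencil contributes $3l-2$ to the depth. So the depth itself is unbounded.

Some lower bound on the depth is needed in Theorem~\ref{thm-depth}. Consider the same character for the nine lines $(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$. It is marked by the two pencils
$$[x^3-y^3:y^3-z^3]\qquad\text{and}\qquad[z^3(x^3-y^3):x^3(y^3-z^3)],$$
both with target $\PP^1_{3,3,3}$. They give non-proportional holomorphic forms on the triple plane, so no single pencil accounts for the depth. Hence $C\ge2$.

\subsection{The orders $4$, $6$ and $10$}
For these orders the exponent obtained in the proof of Theorem~\ref{thm-main} may be as small as $1/4$, $1/6$ or $3/10$. The argument of Lemma~\ref{lem-growth} still gives linear growth. However, the web may now have three or more directions while the inequality $\rho_jA\le jn$ is far from an equality. Lemma~\ref{lem-small} and the final count of section~\ref{sec-three} both depend on its being nearly an equality. We do not know whether Theorem~\ref{thm-main} holds for these three orders.

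\end{document}
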